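\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{fullpage}

\newcommand{\disk}{\mathbb{D}}
\newcommand{\circl}{\mathbb{S}^1}
\newcommand{\riem}{\Sigma}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\capa}{cap}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Transmission and the Carath\'eodory distance]{Transmission through quasicircles and the Carath\'eodory distance on Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

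\begin{abstract}
Let $G$ be a Fuchsian group. Each point of its Teichm\"uller space determines a quasicircle, through which harmonic functions of finite Dirichlet energy can be transmitted.

We show that the norm of this transmission controls the dilatation of the best $G$-equivariant quasiconformal extension. It follows that the Carath\'eodory and Teichm\"uller distances are bi-Lipschitz equivalent on every Teichm\"uller space, with a universal constant. It also follows that a circle homeomorphism which is compatible with $G$ and has a $K$-quasiconformal extension has an equivariant extension of dilatation at most $CK^2$. The exponent $2$ is optimal for the group of every compact surface of genus at least two.
\end{abstract}

\maketitle

\begin{section}{Introduction}

Let $G$ be a Fuchsian group and let $T(G)$ be its Teichm\"uller space. If two points of $T(G)$ are far apart in the Teichm\"uller distance $d_G$, is there a holomorphic map into the disk which keeps them comparably far apart? The best that such maps can do is measured by the Carath\'eodory distance $c_G$, and $c_G\leq d_G$ by the Schwarz lemma. In this paper we answer the question affirmatively. Our main result (Theorem \ref{th:main}) is that
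\[ d_G\leq C\,c_G \qquad\text{and}\qquad d_G\leq 2\,c_G+C, \]
where $C$ is an absolute constant. No finiteness assumption is made on $G$.\\

The comparison of these two distances goes back to C. Earle \cite{Earle}, who proved that $c_G$ is complete and asked whether it equals $d_G$; see \cite{DongMitra} for more recent work on completeness. I. Kra \cite{Kra} proved equality on abelian Teichm\"uller disks. V. Markovi\'c \cite{Markovic} showed that equality fails for compact surfaces of genus at least two, and Y. Lin and Markovi\'c \cite{LinMarkovic} extended this to all but at most seven Teichm\"uller spaces of dimension at least two. This leaves the problem of how far apart the distances can be. Their \emph{infinitesimal} forms are known to be comparable, and they belong to the family of equivalent canonical metrics studied by K. Liu, X. Sun and S.-T. Yau \cite{LSY} and S.-K. Yeung \cite{Yeung}. However, $c_G$ is not defined by integrating its infinitesimal form (a distinction stressed in \cite{LinMarkovic}), and those results give no lower bound for it at large distances. We know of no earlier linear lower bound, even for compact surfaces of one fixed genus.\\

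Our tool is the transmission of E. Schippers and W. Staubach \cite{SS_sphere}, \cite{SS_transmission}. It takes a harmonic function of finite energy on one side of a quasicircle to the harmonic function on the other side with the same boundary values. They bound it by straightening the curve quasiconformally and applying the Dirichlet principle. In this way a quasiconformal map gives a bound on transmission. We need to go in the other direction, and to do so equivariantly. Let $N$ be the norm of transmission through the quasicircle attached to a point of $T(G)$. Let $K_1$ and $K_G$ be the least dilatations of arbitrary and of equivariant extensions of the corresponding circle homeomorphism. We prove (Theorem \ref{th:equivariant}) that
\[ N^2\leq K_1\leq K_G\leq CN^4. \]
Since $\log N$ is a lower bound for the Carath\'eodory distance, the main result follows.

Two other consequences are worth noting. The first is that $K_G\leq CK_1^2$. The existence of equivariant extensions is due to P. Tukia \cite{Tukia} and to A. Douady and Earle \cite{DouadyEarle}, and the estimates for the Douady--Earle extension in \cite{DouadyEarle}, \cite{HuMuzician} are exponential in $K_1$. The Ahlfors--Weill theorem gives the exponent $3$ infinitesimally. (We recall the exponent $3$ also being quoted globally, with attribution to Earle, F. Gardiner and N. Lakic; we have not verified that statement and do not use it.) C. McMullen \cite{McM_amenable} showed that $K_1<K_G$ for compact surfaces, unless both equal one. We find that along the iterates of any pseudo-Anosov map, $K_1$ is the square root of $K_G$ up to logarithmic factors (Theorem \ref{th:pA}). So the exponent $2$ is the right one.

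The second concerns the map which sends a compact surface to the Jacobians of all its finite covers. McMullen \cite{McM_entropy} proved that it is a contraction in most directions. We show that on Teichm\"uller space it is nevertheless a bi-Lipschitz embedding, which loses at most a factor of two at large distances.\\

The main difficulty is that transmission does not see the group. Lengths of closed geodesics do see it, but they do not control $d_G$ in the thin part \cite{ChoiRafi}. We use earthquakes instead. Transmission bounds the earthquake measure from both sides of the quasicircle, and this allows us to continue the earthquake path holomorphically near both of its ends. The continuation is built by sewing, with no reference to $G$, and the identity theorem then forces it to stay in $T(G)$.

Several ingredients are borrowed. The relation between $N$ and the Grunsky norm is the theorem of R. K\"uhnau \cite{Kuhnau} and M. Schiffer \cite{Schiffer} on Fredholm eigenvalues. Grunsky functionals were applied to the complex geometry of Teichm\"uller spaces by H. Shiga \cite{Shiga} and S. Krushkal (see \cite{Krushkal}). The continuation of earthquakes to a half-plane is due to McMullen \cite{McM_quake}. D. Epstein, A. Marden and Markovi\'c \cite{EMM} developed it on the disk, and combined it with holomorphic motions to prove Sullivan's convex hull theorem. Section \ref{se:finite} is a version of their construction; we include proofs because the size of the parameter domain matters here. We do not determine the best coefficient of $c_G$ in the main result, see Remark \ref{re:best}.\\

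The letter $C$ stands for a positive constant which may change at each occurrence. It is absolute, except in Section \ref{se:pA}.

\end{section}

\begin{section}{Preliminaries}

\begin{subsection}{Teichm\"uller spaces}
We begin by fixing notation; see \cite{Lehto} for background. Let $\disk$ be the unit disk and $\disk^*$ its exterior in the sphere. Hyperbolic lengths refer to curvature $-1$. By the Poincar\'e distance we mean half of the hyperbolic distance, so that the Poincar\'e distance from $0$ to $r\in(0,1)$ is $\artanh r$.

Let $\nu\in L^\infty(\disk)$ with $\|\nu\|_\infty<1$. Denote by $f^\nu$ the quasiconformal self-map of $\disk$ with Beltrami coefficient $\nu$ which fixes $1,i,-1$. Denote by $w^\nu$ the quasiconformal map of the sphere which has coefficient $\nu$ in $\disk$, is conformal in $\disk^*$, and equals $z+O(1/z)$ at infinity. The boundary map $h=f^\nu|_{\circl}$ and the restriction $w^\nu|_{\disk^*}$ determine each other.

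For a Fuchsian group $G$, the space $T(G)$ consists of the maps $h$ obtained from $G$-invariant coefficients $\nu$. The trivial group is denoted by $1$. We identify a quasisymmetric map with the point of $T(1)$ obtained by postcomposing it with a M\"obius map. Set
\[ K_G(h)=\inf\frac{1+\|\nu\|_\infty}{1-\|\nu\|_\infty}, \qquad d_G(\id,h)=\frac12\log K_G(h), \]
where the infimum is over all $G$-invariant $\nu$ representing $h$.

Let $S_h$ be the Schwarzian derivative of $w^\nu|_{\disk^*}$. The Bers embedding $h\mapsto S_h$ identifies $T(G)$ with a bounded domain in the Banach space $B(G)$ of $G$-invariant holomorphic quadratic differentials on $\disk^*$ with finite norm $\|S\|=\sup(|z|^2-1)^2|S(z)|$. The Carath\'eodory distance $c_G(x,y)$ is the supremum of the Poincar\'e distances between $F(x)$ and $F(y)$, over all holomorphic $F:T(G)\to\disk$.

We use the following facts, valid for every $G$.
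\begin{enumerate}
\item[(T1)] For $x\in T(G)$, the map $h\mapsto h\circ x^{-1}$ is a biholomorphism of $T(1)$ which takes $T(G)$ isometrically onto $T(xGx^{-1})$.
\item[(T2)] For $h\in T(1)$, the following are equivalent: $h\in T(G)$; $S_h\in B(G)$; $hGh^{-1}$ consists of M\"obius maps \cite{Tukia}, \cite{DouadyEarle}.
\item[(T3)] Holomorphic maps $\disk\to T(G)$ do not increase distance, from the Poincar\'e distance to $d_G$. This is the Royden--Gardiner theorem; see \cite{EKK}.
\item[(T4)] If $h\in T(G)$ and $\|S_h\|<2$, then $\tanh d_G(\id,h)\leq\|S_h\|/2$ \cite{AhlforsWeill}.
\end{enumerate}
Directly from the definitions and the Schwarz lemma, on $T(G)$ we have
\begin{equation}\label{eq:trivial}
 c_1\leq c_G\leq d_G \qquad\text{and}\qquad c_1\leq d_1\leq d_G.
\end{equation}

\begin{lemma}\label{le:compact}
Let $h_n\in T(1)$ with $K_1(h_n)$ bounded. Then along a subsequence $h_n$ converges uniformly to some $h\in T(1)$, and $S_{h_n}\to S_h$ locally uniformly.
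\end{lemma}
\begin{proof}
Choose representatives $\nu_n$ with $\sup\|\nu_n\|_\infty<1$. Along a subsequence, $f^{\nu_n}$ and $w^{\nu_n}$ converge uniformly to normalized quasiconformal maps $f$ and $w$. The map $w$ is conformal in $\disk^*$, and $w\circ f^{-1}$ is conformal in $\disk$. Hence $w=w^\nu$, where $\nu$ is the coefficient of $f$, and we may take $h=f|_{\circl}$.
\end{proof}
\end{subsection}

\begin{subsection}{Transmission}
For a Jordan domain $\riem$, let $\mathcal{D}(\riem)$ be the space of real harmonic functions with finite energy $D_\riem(u)=\iint_\riem|\nabla u|^2$. It carries the semi-norm $D_\riem^{1/2}$. Boundary values are non-tangential limits, taken after mapping $\riem$ conformally onto $\disk$. A subset of $\partial\riem$ is null if it corresponds under this map to a set of logarithmic capacity zero.

\begin{theorem}[\cite{SS_sphere}, \cite{SS_transmission}]\label{th:SS}
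Let $\riem_1$ and $\riem_2$ be the components of the complement of a quasicircle. They have the same null sets. For each $u\in\mathcal{D}(\riem_1)$ exactly one function $\mathfrak{O}(\riem_1,\riem_2)u\in\mathcal{D}(\riem_2)$ has the same boundary values as $u$ off a null set. The operator $\mathfrak{O}(\riem_1,\riem_2)$ is bounded, and so is its inverse $\mathfrak{O}(\riem_2,\riem_1)$.
\end{theorem}

An element of $\mathcal{D}(\disk)$ is the Poisson integral of its boundary values. So if $u$ is continuous up to the quasicircle, then so is its transmission, and the two agree everywhere on the curve.

To $h\in T(1)$ we attach the domains $\riem_1=w^\nu(\disk)$ and $\riem_2=w^\nu(\disk^*)$. They are parametrized conformally by $w^\nu\circ(f^\nu)^{-1}$ and $w^\nu$ respectively. Thus the point of the quasicircle with parameter $z\in\circl$ from the side $\riem_2$ has parameter $h(z)$ from the side $\riem_1$.

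\begin{definition}
$N(h)$ is the norm of $\mathfrak{O}(\riem_1,\riem_2)$ for these two domains.
\end{definition}
\end{subsection}

\begin{subsection}{Earthquakes}
A measured lamination $\mu$ is a Radon measure on the space of complete geodesics of $\disk$, whose support consists of disjoint geodesics, called leaves. Its Thurston norm $\|\mu\|$ is the supremum, over closed geodesic segments of length one, of the mass of the set of leaves meeting the segment. The components of the complement of the leaves are called gaps.

A right earthquake acts by an isometry on each leaf and gap. Seen from any one of these pieces, every other piece is translated to the right, and a measured lamination records the amount of translation. Left earthquakes are defined symmetrically. The following results are due to W. Thurston \cite{Thurston}; for (E2) see also \cite{GHL} and \cite{Saric}.
\begin{enumerate}
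\item[(E1)] Every orientation-preserving homeomorphism $h$ of $\circl$ is the boundary map of a right earthquake, whose measure $\mu$ is determined by $h$. The inverse $h^{-1}$ is the boundary map of a left earthquake with measure $\mu'=h_*\mu$.
\item[(E2)] If $\|\mu\|<\infty$, then $\mu$ is the measure of exactly one point $h^\mu\in T(1)$. If $\mu_n\to\mu$ in the weak* sense and $\sup\|\mu_n\|<\infty$, then $h^{\mu_n}\to h^\mu$ pointwise, and hence uniformly.
\item[(E3)] The isometry acting at $y\in\disk$, relative to the one acting at $x\in\disk$, is a limit of products of translations along the leaves meeting the segment $[x,y]$. Up to translations along leaves through $x$ or $y$, it depends only on the restriction of $\mu$ to the leaves meeting $[x,y]$.
\end{enumerate}
We always write $\mu'=(h^\mu)_*\mu$.

For four points in cyclic order set
\[ \mathrm{cr}(a,b,c,d)=\frac{(b-a)(d-c)}{(c-b)(d-a)}. \]
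Let $\|h\|_{\mathrm{cr}}$ be the supremum of $|\log\mathrm{cr}(h(a),h(b),h(c),h(d))|$ over all quadruples of cross-ratio one.

\begin{theorem}[F. Gardiner, J. Hu and N. Lakic \cite{GHL}; see also \cite{Hu}]\label{th:GHL}
The measure of a left or right earthquake with boundary map $h$ has Thurston norm at most $C\|h\|_{\mathrm{cr}}$.
\end{theorem}
\end{subsection}
\end{section}

\begin{section}{Comparison of distances}
We first extract two kinds of information from the norm of transmission, and then use earthquakes to construct equivariant maps.

\begin{subsection}{The norm of transmission}
The first proposition is a form of the K\"uhnau--Schiffer theorem.

\begin{proposition}\label{pr:grunsky}
Let $h\in T(1)$. Then $\mathfrak{O}(\riem_2,\riem_1)$ also has norm $N(h)$, and
\[ \log N(h)\leq c_1(\id,h), \qquad \|S_h\|\leq 6\tanh\log N(h). \]
\end{proposition}
\begin{proof}
Write $w=w^\nu$, and define the symmetric Grunsky matrix $B=(\sqrt{mn}\,b_{mn})$ by
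\[ \log\frac{w(z)-w(\zeta)}{z-\zeta}=-\sum_{m,n\geq1}b_{mn}z^{-m}\zeta^{-n},\qquad z,\zeta\in\disk^*. \]
Let $F_n$ be the Faber polynomials of $w$. For a finitely supported sequence $\xi$, the polynomial $P=\sum\xi_nF_n/\sqrt n$ satisfies
\[ P(w(z))=\sum_{n\geq1}\frac{\xi_n}{\sqrt n}z^n+\sum_{n\geq1}\frac{(B\xi)_n}{\sqrt n}z^{-n}, \]
see \cite[Chapter 3]{Pommerenke}. Let $u=\re P$. Comparing boundary values shows that the transmission of $u$, composed with $w$, is $\re\sum(\bar\xi+B\xi)_nz^{-n}/\sqrt n$. Since quasicircles have area zero, the area formula gives
\begin{equation}\label{eq:energies}
 D_{\riem_1}(u)=\pi(\|\xi\|^2-\|B\xi\|^2),\qquad
 D_{\riem_2}(\mathfrak{O}(\riem_1,\riem_2)u)=\pi\|\bar\xi+B\xi\|^2 .
\end{equation}
In particular $\kappa=\|B\|\leq1$.

The real-linear operator $A\xi=\overline{B\xi}$ is self-adjoint for the real inner product of $\ell^2$, and anticommutes with multiplication by $i$. Hence the extreme points of its spectrum are $\pm\kappa$, and $\kappa$ is the supremum of $|\xi^TB\xi|$ over finitely supported unit vectors. For each such vector, $h\mapsto\xi^TB\xi$ is holomorphic on $T(1)$, is bounded by one, and vanishes at $\id$. Therefore $\artanh\kappa\leq c_1(\id,h)$, and so $\kappa<1$.

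The second energy in \eqref{eq:energies}, divided by the first, equals
\[ \frac{\langle(1+A)^2\xi,\xi\rangle}{\langle(1-A^2)\xi,\xi\rangle}. \]
By the spectral theorem its supremum is $(1+\kappa)/(1-\kappa)$, and its infimum is the reciprocal of this. Real parts of polynomials are dense in $\mathcal{D}(\riem_1)$, because $\riem_1$ is a Jordan domain. By Theorem \ref{th:SS}, both transmissions therefore have norm $N(h)$, and $\log N(h)=\artanh\kappa$.

Finally, $S_h(z)=-6\,\xi^TB\xi$ for $\xi_n=\sqrt n\,z^{-n-1}$, and this vector has $\|\xi\|^2=(|z|^2-1)^{-2}$. Thus $\|S_h\|\leq6\kappa$.
\end{proof}

Next we transmit the extremal functions of quadrilaterals, in the manner of A. Beurling and L. Ahlfors \cite{BeurlingAhlfors}.

\begin{lemma}\label{le:two_sides}
Let $h\in T(1)$ have right earthquake measure $\mu$. Then
\[ \|\mu\|\leq CN(h)^2\qquad\text{and}\qquad\|\mu'\|\leq CN(h)^2. \]
\end{lemma}
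\begin{proof}
For disjoint closed arcs $I,J\subset\circl$, let $\capa(I,J)$ be the least energy of a continuous function on the closed disk which equals $0$ on $I$ and $1$ on $J$. The minimizer is harmonic. Reflect it to $\disk^*$, move it to $\riem_2$, and transmit it to $\riem_1$. This gives
\[ \capa(h(I),h(J))\leq N(h)^2\capa(I,J). \]

For a quadruple of cross-ratio one, both pairs of opposite arcs have capacity one. Pass to the upper half-plane and normalize the image quadruple to be $(-r,0,1,\infty)$, which has cross-ratio $r$. Suppose $r>1$. Integration over the semicircles $|z|=s$, $1<s<r$, shows that a function equal to $0$ on $[-r,0]$ and to $1$ on $[1,\infty]$ has energy at least $\pi^{-1}\log r$. If $r<1$ we use the other pair of arcs. Thus $\|h\|_{\mathrm{cr}}\leq\pi N(h)^2$.

Transmitting in the opposite direction gives $\|h^{-1}\|_{\mathrm{cr}}\leq\pi N(h)^2$, by Proposition \ref{pr:grunsky}. Now apply (E1) and Theorem \ref{th:GHL}.
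\end{proof}
\end{subsection}

\begin{subsection}{Earthquakes along finitely many geodesics}\label{se:finite}

\begin{definition}
A measured lamination is elementary if it has finitely many leaves, no two of which share an endpoint.
\end{definition}

Let $\mu$ be elementary. For $t\in\mathbb{C}$ we attach a M\"obius map $E^t_P$ to each gap $P$ as follows. On one chosen gap it is the identity. If $P$ and $Q$ are adjacent along a leaf of mass $m$, then
\[ E^t_Q=E^t_P\circ\exp(tmV), \]
where $V$ is the holomorphic vector field on the sphere which generates unit speed translation along the leaf, to the right as seen from $P$. Let $h_t$ be the map from $\circl$ to the sphere which equals $E_P^t$ on $\overline{P}\cap\circl$. It is well defined, since $V$ vanishes at the ends of the leaf, and $h_t(z)$ is holomorphic in $t$. For $t\geq0$ it represents the point $h^{t\mu}$.

\begin{lemma}\label{le:injective}
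If $4|t|\,\|\mu\|<1$, then $h_t$ is injective.
\end{lemma}
\begin{proof}
Given two distinct points of the circle, pass to the upper half-plane so that they become $0$ and $\infty$. If no leaf crosses the imaginary axis, then both points lie in the closure of one gap, and their images are distinct. Otherwise let the crossing leaves meet the axis at heights $r_1<\dots<r_n$. Denote their masses by $m_j$ and their endpoints by $a_j<0<b_j$, so that $a_jb_j=-r_j^2$. Their vector fields are
\[ V_j(z)=\pm\frac{(z-a_j)(z-b_j)}{b_j-a_j}, \]
and we must show that
\begin{equation}\label{eq:flow}
 \exp(-tm_nV_n)\circ\dots\circ\exp(-tm_1V_1)(0)\neq\infty .
\end{equation}

Since $b_j-a_j\geq\max(2r_j,|a_j+b_j|)$, we have $|V_j(z)|\leq2r_j$ for $|z|\leq r_j$. Dividing the axis below $ir_j$ into segments of length one gives
\[ \sum_{k\leq j}m_kr_k\leq r_j\|\mu\|\sum_{l\geq0}e^{-l}\leq2r_j\|\mu\|. \]
Now start at $0$, and follow the fields $-tm_1V_1,\dots,-tm_nV_n$ in turn, each for unit time. Suppose that there is a first moment at which the trajectory, during its $j$th stage, reaches $|z|=r_j$. Its Euclidean length up to that moment is at most
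\[ 2|t|\sum_{k\leq j}m_kr_k\leq4|t|\,\|\mu\|\,r_j<r_j, \]
which is impossible. So the trajectory ends in $|z|<r_n$, proving \eqref{eq:flow}.
\end{proof}

For $M\geq1$ define the domain
\[ \Omega_M=\{\im t>0\}\cup\Big\{|t|<\frac1{4M}\Big\}\cup\Big\{|t-1|<\frac1{4M}\Big\}. \]

\begin{proposition}\label{pr:finite}
Let $\mu$ be elementary, with $\|\mu\|\leq M$ and $\|\mu'\|\leq M$. There is a holomorphic map $\Phi:\Omega_M\to T(1)$ such that $\Phi(t)=h^{t\mu}$ for all real $t\geq0$ in $\Omega_M$.
\end{proposition}
\begin{proof}
We continue the path $t\mapsto h_t\in T(1)$, $t\in\mathbb{R}$, in three ways.

First attach to each leaf a crescent of angle $\delta$, bounded by the leaf and by a circular arc with the same endpoints. For small $\delta$ the crescents are disjoint. Consider one of them in half-plane coordinates in which it is the sector $\pi/2\leq\arg z\leq\pi/2+\delta$, the leaf being the imaginary axis. Let $m$ be the mass of the leaf, and $P$ the adjacent gap in $\re z>0$. For real $t$ define
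\[ f_t(z)=E^t_P\big(z\,e^{tm(\arg z-\pi/2)/\delta}\big) \]
on the crescent. On the part of any gap $Q$ outside the crescents, set $f_t=E_Q^t$. These pieces fit together to give a quasiconformal self-map of the disk with boundary values $h_t$. Its Beltrami coefficient vanishes off the crescents, and in the coordinate $\log z$ on a crescent it is the constant
\[ -\frac{tm}{tm+2i\delta}. \]
This expression is holomorphic in $t$, and has modulus less than one when $\im t>-\delta/m$. So the path extends holomorphically to a half-plane $\{\im t>-\eta\}$ with $\eta>0$. (For $\im t>0$ the effect is to sew in an additional crescent of angle $m\im t$ along the leaf.)

Secondly, by Lemma \ref{le:injective}, $h_t$ is a holomorphic motion of $\circl$ over $|t|<1/(4M)$. By Z. S\l odkowski's theorem \cite{Slodkowski} it extends to a holomorphic motion $W_t$ of the sphere. The maps $W_t$ are quasiconformal, and their Beltrami coefficients depend holomorphically on $t$ \cite{BersRoyden}. Restricting the coefficients to $\disk$, we obtain a holomorphic map of $\{|t|<1/(4M)\}$ into $T(1)$. For real $t$ its value is $h_t$, since $W_t$ is then a self-map of $\disk$ extending $h_t$.

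Thirdly, let $h'_t$ be the family constructed from $\mu'$. The recursion for $E^t_P$ shows that, up to M\"obius normalization, $h_{1+t}=h'_t\circ h^\mu$ for real $t$. Applying the previous paragraph to $\mu'$ and using (T1), we extend the path holomorphically to $|t-1|<1/(4M)$.

The two disks are disjoint, and each meets the half-plane in a convex set containing a real interval. By the identity theorem the three extensions are compatible.
\end{proof}

Observe that $\delta$ and $\eta$ depend on $\mu$, but $\Omega_M$ depends only on $M$. This is what allows us to pass to a limit.
\end{subsection}

\begin{subsection}{Equivariant extension for general Fuchsian groups}
We need to approximate a lamination while keeping control of both Thurston norms.

\begin{lemma}\label{le:approx}
If $\|\mu\|<M$ and $\|\mu'\|<M$, then $\mu$ is a weak* limit of elementary laminations $\mu_n$ with $\|\mu_n\|<M$ and $\|\mu_n'\|<M$.
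\end{lemma}
\begin{proof}
We first claim that if laminations $\sigma_k$ converge to $\sigma$, with all supports in one compact set $\mathcal{K}$ of geodesics, then
\begin{equation}\label{eq:usc}
 \limsup\|\sigma_k\|\leq\|\sigma\|.
\end{equation}
Indeed, any sequence of unit segments $I_k$ has a subsequence converging in the closed disk, either to a unit segment or to a point of $\circl$. Let $Z$ be the compact set of geodesics in $\mathcal{K}$ whose closures meet the limit. In both cases all members of $Z$ meet a single unit segment; in the second case one takes a segment close to their common endpoint. So $\sigma(Z)\leq\|\sigma\|$. Every neighbourhood of $Z$ eventually contains all members of $\mathcal{K}$ which meet $I_k$, and \eqref{eq:usc} follows.

Now let $\sigma$ be the restriction of $\mu$ to the geodesics meeting the closed hyperbolic disk of radius $R$ about $0$. This disk is convex. So by (E3), $h^\sigma$ and $h^\mu$ agree up to a M\"obius map at the endpoints of the leaves of $\sigma$. Thus $\sigma'$ is a M\"obius image of a restriction of $\mu'$, and $\|\sigma\|,\|\sigma'\|<M$.

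Approximate $\sigma$ by finite sums of point masses on its support. Separating common endpoints by a small perturbation, we obtain elementary laminations $\sigma_k\to\sigma$ with supports in a fixed compact set. By \eqref{eq:usc}, $\|\sigma_k\|<M$ for large $k$, so $h^{\sigma_k}\to h^\sigma$ uniformly by (E2). Hence $\sigma_k'\to\sigma'$, again with supports in a fixed compact set, and \eqref{eq:usc} gives $\|\sigma_k'\|<M$ for large $k$. Since $\sigma\to\mu$ as $R\to\infty$, a diagonal sequence has the required properties.
\end{proof}

\begin{theorem}\label{th:equivariant}
There is an absolute constant $C$ such that for every Fuchsian group $G$ and every $h\in T(G)$,
\[ N(h)^2\leq K_1(h)\leq K_G(h)\leq CN(h)^4. \]
In particular $K_G(h)\leq CK_1(h)^2$.
\end{theorem}
\begin{proof}
The first two inequalities follow from Proposition \ref{pr:grunsky} and \eqref{eq:trivial}. For the third, write $h=h^\mu$ and set $M=1+\max(\|\mu\|,\|\mu'\|)$. By Lemma \ref{le:two_sides} and the fact that $N(h)\geq1$, we have $M\leq CN(h)^2$.

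Take $\mu_n$ as in Lemma \ref{le:approx}, and let $\Phi_n:\Omega_M\to T(1)$ be given by Proposition \ref{pr:finite}. The Bers embedding is bounded. So by Montel's theorem, after passing to a subsequence, $S_{\Phi_n(t)}(z)$ converges locally uniformly on $\Omega_M\times\disk^*$ to a holomorphic function $S(t,z)$. The map $t\mapsto S(t,\cdot)$ is bounded in $B(1)$, and hence is holomorphic into $B(1)$ by the Cauchy estimates.

Since $\Phi_n(0)=\id$ and $\Omega_M$ is connected, (T3) shows that $K_1(\Phi_n(t))$ is bounded in $n$ for each fixed $t$. By Lemma \ref{le:compact}, $S(t,\cdot)=S_{\Phi(t)}$ for some $\Phi(t)\in T(1)$. The same lemma and (E2) show that
\[ \Phi(t)=h^{t\mu}\qquad\text{for real }t\geq0\text{ in }\Omega_M. \]
In particular $\Phi(0)=\id$ and $\Phi(1)=h$.

We now bring in the group. For $g\in G$, the maps $h\circ g$ and $h$ differ by postcomposition with a M\"obius map. By the uniqueness in (E1), $\mu$ is $G$-invariant. By the uniqueness in (E2), each $h^{t\mu}$ then conjugates $G$ to a M\"obius group. So by (T2), $S(t,\cdot)$ lies in the closed subspace $B(G)$ for $0\leq t<1/(4M)$. The identity theorem extends this to all $t\in\Omega_M$. Using (T2) once more, we see that $\Phi$ is a holomorphic map into $T(G)$.

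Set $\epsilon=1/(8M)$, and apply (T3) on each of the three pieces of $\Omega_M$. The two disks give
\[ d_G(\Phi(0),\Phi(i\epsilon))\leq\tfrac12\log3,\qquad d_G(\Phi(1+i\epsilon),\Phi(1))\leq\tfrac12\log3. \]
The hyperbolic distance $s$ from $i\epsilon$ to $1+i\epsilon$ in the upper half-plane satisfies $2\cosh s=2+\epsilon^{-2}$, so
\[ d_G(\Phi(i\epsilon),\Phi(1+i\epsilon))\leq\tfrac12\log(2+\epsilon^{-2}). \]
Adding these, we obtain $K_G(h)\leq9(2+64M^2)\leq CN(h)^4$.
\end{proof}
\end{subsection}

\begin{subsection}{Pseudo-Anosov maps}\label{se:pA}
In this section we show that the exponents in the upper bounds of Theorem \ref{th:equivariant} cannot be lowered.

Let $G$ be torsion-free with $\disk/G$ compact, and fix a pseudo-Anosov mapping class with stretch factor $\lambda>1$. Let $f:\disk\to\disk$ be a lift of a quasiconformal representative, let $h$ be its boundary map, and let $\varphi(g)=fgf^{-1}$ be the induced automorphism of $G$. Here the constants $C$ and $c$ may depend on $G$ and $f$, but not on $n$. The mapping class translates a Teichm\"uller geodesic by the distance $\log\lambda$ \cite{Bers}, so the iterates of $h$ satisfy
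\begin{equation}\label{eq:bers}
 C^{-1}\lambda^{2n}\leq K_G(h^n)\leq C\lambda^{2n}.
\end{equation}

Let $\Delta$ be the hyperbolic diameter of $\disk/G$. Let $U$ be the closed hyperbolic disk of radius $2\Delta+1$ about $0$. Then $\mathcal{S}=\{g\in G: g(0)\in U\}$ is a finite symmetric generating set. For each $s\in\mathcal{S}$ choose a shortest word representing $\varphi^n(s)$. Let $P_n\subset G$ be the set of elements represented by initial subwords of these words, including the empty one.

\begin{lemma}\label{le:convolution}
For $n\geq1$ and every non-negative $r\in\ell^2(G)$,
\[ \sum_{g\in G}\Big(\sum_{p\in P_n}r(gp)\Big)^2\leq Cn^c\lambda^n\sum_{g\in G}r(g)^2. \]
\end{lemma}
\begin{proof}
We first count $P_n$. The pseudo-Anosov homeomorphism itself has a lift $f_0$ inducing $\varphi$, and $f_0$ is $\lambda$-Lipschitz for a $G$-invariant singular flat metric $d$. For a base point $o$ we have $d(o,f_0^n(o))\leq C(1+\lambda+\dots+\lambda^{n-1})$. Since $\varphi^n(s)f_0^n(o)=f_0^n(so)$,
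\[ d(o,\varphi^n(s)o)\leq2\,d(o,f_0^n(o))+\lambda^nd(o,so)\leq C\lambda^n. \]
The word metric is quasi-isometric to $d$, so $|P_n|\leq C\lambda^n$.

Next let $\widehat G=\langle G,t\mid tgt^{-1}=\varphi(g)\rangle$, with generators $\mathcal{S}\cup\{t^{\pm1}\}$. We claim that $P_n$ lies in the ball of radius $Cn$ in $\widehat G$. Fix words of length at most $L$ for the elements $\varphi(s)$, $s\in\mathcal{S}$. Substituting them $n$ times gives a word of length at most $L^n$ for $\varphi^n(s)$. Each of its initial subwords represents an element $\varphi(p)q=tpt^{-1}q$, where $p$ is an initial subword from the previous stage and $q$ has length at most $L$. By induction these elements have length at most $(L+2)n$ in $\widehat G$. Now $G$ is a hyperbolic group. So a geodesic in its Cayley graph stays within distance $C(1+\log\ell)$ of any path of length $\ell\geq1$ with the same ends \cite[III.H.1.6]{BH}. This proves the claim.

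By Thurston's hyperbolization theorem \cite{Otal}, $\widehat G$ is the fundamental group of a closed hyperbolic three-manifold. It therefore has the rapid decay property of P. Jolissaint \cite{Jolissaint} and P. de la Harpe \cite{Harpe}: if $a$ is supported in the ball of radius $R$, then convolution by $a$ has norm at most $C(1+R)^c\|a\|_{\ell^2}$ on $\ell^2(\widehat G)$. Extend $r$ by zero, and take for $a$ the characteristic function of $P_n^{-1}$.
\end{proof}

The triangle inequality alone would give $\lambda^{2n}$ in this lemma. The gain of a square root carries over to the dilatation.

\begin{theorem}\label{th:pA}
For $n\geq1$,
\[ C^{-1}\lambda^n\leq N(h^n)^2\leq K_1(h^n)\leq Cn^c\lambda^n. \]
\end{theorem}
\begin{proof}
The first two inequalities follow from Theorem \ref{th:equivariant} and \eqref{eq:bers}. For the last we use a length-area argument on polygons.

Let $A\subset\circl$ be finite, with at least four points, and call the components of $\circl\setminus A$ sides. Let $K_A$ be the least dilatation of a quasiconformal self-map of $\disk$ which agrees with $h^n$ on $A$. By compactness $K_1(h^n)=\sup_AK_A$, so it suffices to bound $K_A$. We may assume $K_A>1$.

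Apply Teichm\"uller's theorem to the double, which is the sphere punctured at $A$. The extremal map $F$ has the form $x+iy\mapsto K_Ax+iy$ in the natural coordinates of quadratic differentials $q$ and $\psi$. These are real along $\circl$, and holomorphic apart from at most simple poles in $A$ and $h^n(A)$ respectively. With norms taken in $L^1(\disk)$, we have $\|\psi\|=K_A\|q\|$.

We recall two facts from \cite[\S\S14--17]{Strebel}. Since $q$ has no poles in $\disk$, all but finitely many of its horizontal trajectories $\alpha$ in $\disk$ are cross-cuts joining two sides, and these double to closed trajectories. Also, a closed trajectory has least length in its free homotopy class on the punctured sphere. Now $F$ and $h^n$ take each side to the same arc. So if $\alpha$ has endpoints $z_\pm$, and $\beta$ is any path in $\disk$ with endpoints $h^n(z_\pm)$, then the doubles of $\beta$ and $F(\alpha)$ are freely homotopic. Therefore
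\begin{equation}\label{eq:length}
 K_A\int_\alpha|q|^{1/2}|dz|=\int_{F(\alpha)}|\psi|^{1/2}|dz|\leq\int_\beta|\psi|^{1/2}|dz|.
\end{equation}

Let $\rho$ be the density of the hyperbolic metric, and define
\[ r(g)=\sup_{gU}\frac{|\psi|^{1/2}}{\rho},\qquad
 \tilde r(g)=\sum_{p\in P_n}r(\varphi^n(g)p),\qquad
 \tau=\rho\sum_{g\in G}\tilde r(g)\chi_{gU}. \]
By the mean value inequality, $|\psi|/\rho^2$ at any point is at most a constant times the integral of $|\psi|$ over the hyperbolic unit disk about that point. Translates of a compact set by $G$ have bounded overlap, so $\sum r(g)^2\leq C\|\psi\|$. Since $\varphi^n$ permutes $G$, Lemma \ref{le:convolution} gives
\begin{equation}\label{eq:area}
 \iint_\disk\tau^2\leq C\sum_g\tilde r(g)^2\leq Cn^c\lambda^nK_A\|q\|.
\end{equation}

Given $\alpha$, we construct $\beta$ as follows. Cut $\alpha$ into consecutive arcs $\alpha_k$, $k\in\mathbb{Z}$, of hyperbolic length one. Choose $g_k\in G$ with $g_k(0)$ within distance $\Delta$ of the initial point of $\alpha_k$. Then $\alpha_k\subset g_kU$, and $s_k=g_k^{-1}g_{k+1}\in\mathcal{S}$. Join $\varphi^n(g_k)(0)$ to $\varphi^n(g_{k+1})(0)$ by the broken geodesic through the points $\varphi^n(g_k)p(0)$, where $p$ runs through the initial subwords of the chosen word for $\varphi^n(s_k)$. The segment starting at such a point lies in $\varphi^n(g_k)pU$ and has length at most $2\Delta+1$. The elements $p$ are distinct, so this broken geodesic has $\psi$-length at most $C\tilde r(g_k)$.

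Let $\beta$ be the concatenation of these paths. Its $k$th piece stays within a distance independent of $k$ from the point $\varphi^n(g_k)(f^n(0))=f^n(g_k(0))$. Hence $\beta$ has the endpoints $h^n(z_\pm)$, and \eqref{eq:length} yields
\[ K_A\int_\alpha|q|^{1/2}|dz|\leq C\sum_k\tilde r(g_k)\leq C\int_\alpha\tau\,|dz|. \]
Integrate over all the trajectories with respect to the transverse measure of $q$. By the Cauchy--Schwarz inequality and \eqref{eq:area},
\[ K_A\|q\|\leq C\iint_\disk\tau|q|^{1/2}\leq C\big(n^c\lambda^nK_A\big)^{1/2}\|q\|. \]
Thus $K_A\leq Cn^c\lambda^n$, with constants independent of $A$.
\end{proof}

Combining this with \eqref{eq:bers} we obtain the following.

\begin{corollary}\label{co:sharp}
For every compact surface $\disk/G$ and every pseudo-Anosov mapping class,
\[ \lim_{n\to\infty}\frac{d_1(\id,h^n)}{d_G(\id,h^n)}=\lim_{n\to\infty}\frac{\log N(h^n)}{d_G(\id,h^n)}=\frac12. \]
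In particular no inequality $K_G\leq CK_1^a$ with $a<2$ holds on $T(G)$, even if $C$ is allowed to depend on $G$.
\end{corollary}
\end{subsection}

\begin{subsection}{Jacobians of finite covers}
We continue to assume that $G$ is torsion-free and $\disk/G$ is compact. Two points $x,y\in T(G)$ and a subgroup $H$ of finite index determine marked compact surfaces $X_H$ and $Y_H$. The markings identify their real first cohomology groups. Each group carries the Hodge norm, which is the $L^2$ norm of the harmonic representative. Let $N_H$ be the norm of the identification $H^1(Y_H,\mathbb{R})\to H^1(X_H,\mathbb{R})$. Then $\log N_H$ is the Kobayashi distance in the Siegel half-space between the two period matrices.

\begin{definition}
The distance between the Jacobians of the finite covers is
\[ j_G(x,y)=\sup_H\log N_H. \]
\end{definition}

\begin{proposition}\label{pr:jacobian}
For $h\in T(G)$ we have $\log N(h)\leq j_G(\id,h)\leq d_G(\id,h)$.
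\end{proposition}
\begin{proof}
Let $f$ be an equivariant $K$-quasiconformal extension of $h$. Pull-back by $f$ multiplies $L^2$ norms of one-forms by at most $K^{1/2}$, and harmonic forms minimize the norm in their cohomology class. So $N_H^2\leq K$, which gives the second inequality.

Let $u\in\mathcal{D}(\disk)$ be continuous on the closed disk, and regard it as a function on $\riem_1$. Its transmission corresponds, after reflection, to the harmonic function on $\disk$ with the boundary values of $u\circ f$. By the Dirichlet principle, the differential of that function is the orthogonal projection of $f^*du$ onto the harmonic forms. Such $u$ are dense, so
\begin{equation}\label{eq:pairing}
 N(h)=\sup\iint_\disk f^*\alpha\wedge\beta,
\end{equation}
where $\alpha$ and $\beta$ range over the real harmonic one-forms on $\disk$ of norm one. The same formula, with forms on $Y_H$ and $X_H$, computes $N_H$.

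Choose a decreasing sequence of normal subgroups $H_k$ of finite index with trivial intersection. By D. Kazhdan's theorem (see the appendix of \cite{McM_entropy}), the Bergman kernels for holomorphic one-forms on $X_{H_k}$ and on $Y_{H_k}$, lifted to $\disk$, converge locally uniformly on the diagonal to the kernel of $\disk$. The convergence then holds off the diagonal too. Indeed, the kernels form a normal family by the Cauchy--Schwarz inequality, and any limit is determined by its diagonal values.

In \eqref{eq:pairing} it is enough to take $\alpha$ and $\beta$ to be real parts of finite linear combinations of kernel forms. Let $\alpha_k$ and $\beta_k$ be the corresponding combinations on $Y_{H_k}$ and $X_{H_k}$. Their lifts converge locally uniformly to $\alpha$ and $\beta$, and their norms tend to one by the reproducing property. A compact set $E\subset\disk$ injects into $X_{H_k}$ for large $k$. The norm of $\beta_k$ off the image of $E$ therefore tends to the norm of $\beta$ off $E$, which is small when $E$ is large. Since $f^*\alpha_k$ is bounded in norm, it follows that
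\[ \iint_{X_{H_k}}f^*\alpha_k\wedge\beta_k\longrightarrow\iint_\disk f^*\alpha\wedge\beta . \]
Thus $\sup_kN_{H_k}\geq N(h)$.
\end{proof}
\end{subsection}

\begin{subsection}{The Carath\'eodory distance}
We can now assemble the main result.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that for every Fuchsian group $G$ and all $x,y\in T(G)$,
\[ c_G(x,y)\leq d_G(x,y)\leq\min\big\{C\,c_G(x,y),\ 2\,c_G(x,y)+C\big\}. \]
The same inequalities hold with $d_1$ in place of $c_G$. If $G$ is torsion-free and $\disk/G$ is compact, they also hold with $j_G$ in place of $c_G$, and for $d_1$ the coefficient $2$ is optimal.
\end{theorem}
\begin{proof}
By (T1) we may assume that $x=\id$, at the cost of replacing $G$ by another Fuchsian group. Write $y=h$ and $\ell=\log N(h)$. By \eqref{eq:trivial} and Propositions \ref{pr:grunsky} and \ref{pr:jacobian}, each of $c_G(\id,h)$, $d_1(\id,h)$ and (when defined) $j_G(\id,h)$ lies between $\ell$ and $d_G(\id,h)$. So it suffices to bound $d_G(\id,h)$ in terms of $\ell$.

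Taking logarithms in Theorem \ref{th:equivariant} gives
\[ d_G(\id,h)\leq2\ell+C_0 \]
with $C_0$ absolute. If $\ell\geq1/6$, this implies $d_G(\id,h)\leq(2+6C_0)\ell$. If $\ell<1/6$, then $\|S_h\|\leq6\ell<1$ by Proposition \ref{pr:grunsky}, and (T4) gives $d_G(\id,h)\leq\artanh(3\ell)\leq4\ell$. The statement on optimality is Corollary \ref{co:sharp}.
\end{proof}

\begin{remark}\label{re:best}
We do not know whether the coefficient $2$ is optimal for $c_G$ itself. Since $c_1\leq d_1$, Corollary \ref{co:sharp} shows that it cannot be improved by using holomorphic maps into the disk which are defined on all of $T(1)$.
\end{remark}
\end{subsection}
\end{section}

\end{document}
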